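\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathbb X}
\newcommand{\Sp}{\mathbb S}
\newcommand{\B}{\mathcal B}
\newcommand{\bx}{\mathbf x}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\Min}{Min}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Vol}{Vol}

\begin{document}

\title[Topologically optimal regularity]{Topologically optimal regularity for minimizing\\ 1/2-harmonic and harmonic mappings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every closed $(k-1)$-connected manifold $N$ of dimension other than four has a Euclidean embedding for which the singular sets of all minimizing $1/2$-harmonic maps and all minimizing harmonic maps into $N$ have codimension at least $k+1$. If $\pi_k(N)\neq0$, no embedding does better. In particular, for every $k$ there is a strictly convex $k$-sphere into which all minimizers are smooth in dimensions $n\le k$. For harmonic maps into round spheres this fails from dimension seven on. The embeddings are built from a handle decomposition, and are designed so that any minimizing cone would violate a first variation identity.
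\end{abstract}

\maketitle

\section{Introduction and main results}

The regularity theory of $1/2$-harmonic maps, begun by Da Lio and Rivi\`ere \cite{DR}, now runs parallel to that of harmonic maps. The singular set of a minimizer has codimension at least two in the first theory \cite{DS,HL,MS} and at least three in the second \cite{SU1}. Both bounds improve when the target has no minimizing tangent maps in low dimensions. This paper determines how large the improvement can be.

Let $\Omega\subset\R^n$ be bounded and open, and let $N\subset\R^d$ be a closed connected smooth submanifold of positive dimension. With $\gamma_n=\pi^{-\frac{n+1}2}\Gamma(\frac{n+1}2)$, put
\[
\mathcal E(u,\Omega)=\frac{\gamma_n}4\iint_{(\R^n\times\R^n)\setminus(\Omega^c\times\Omega^c)}\frac{|u(x)-u(y)|^2}{|x-y|^{n+1}}\,dx\,dy .
\]
A map $u:\R^n\to N$ of finite energy is a \emph{minimizing $1/2$-harmonic map} in $\Omega$ if it minimizes $\mathcal E(\cdot,\Omega)$ among $N$-valued maps equal to $u$ outside $\Omega$. A \emph{minimizing harmonic map} minimizes $\int_\Omega|\nabla u|^2$ among $N$-valued maps with the same boundary values. In both cases $\sing(u)$ is the set of points of $\Omega$ having no neighborhood on which $u$ is continuous.

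\begin{definition}
The submanifold $N$ is \emph{$k$-regular} if every $0$-homogeneous minimizing $1/2$-harmonic map $\R^k\to N$, and every $0$-homogeneous minimizing harmonic map $\R^k\to N$, is constant.
\end{definition}

Since the energy is locally finite, the first condition is automatic for $k=1$ and the second for $k\le2$. Adding a dummy variable preserves minimality, so a $k$-regular target is $j$-regular for $j<k$. Dimension reduction gives the following criterion.

\begin{theorem}[{\cite{SU1}, \cite[Theorem 3.6]{HL}, \cite[Section 3]{MP}}]\label{thm:known}
Let $N$ be $k$-regular and let $u$ be a minimizing $1/2$-harmonic or minimizing harmonic map into $N$. Then $u$ is smooth off $\sing(u)$. This set is empty if $n\le k$, locally finite if $n=k+1$, and of Hausdorff dimension at most $n-k-1$ if $n>k+1$.
\end{theorem}

Naber and Valtorta \cite{NV} turned this criterion into sharp volume and gradient estimates for harmonic maps. Guo, Jiang, Wang, Xiang and Zheng \cite[Theorem 1.6]{GJWXZ} did the same for $1/2$-harmonic maps. These results are conditional on the absence of tangent maps, and leave open which targets satisfy the condition.

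Topology gives one obstruction: a $k$-regular target is $(k-1)$-connected (Proposition \ref{prop:sharp} below). The known examples suggest a second, analytic one. For minimizing harmonic maps into the round sphere $\Sp^k$, $k\ge3$, the optimal codimension is $\min\{k+1,7\}$. This was recently settled by X.~Li \cite{Li1}, after work of Schoen and Uhlenbeck \cite{SU3} and of Lin and Wang \cite{LW}. The number seven comes from the equator map, which is minimizing in dimensions $n\ge7$ \cite{JK,SU3}. The corresponding maps into ellipsoids were studied in \cite{Ba,He}. Krantz \cite{Kr} obtained codimension four for compact Lie groups, and X.~Li \cite{Li2} removed the singularities in dimension seven for round $\Sp^k$, $k\ge7$, and generic boundary data. For $1/2$-harmonic maps into round $\Sp^k$, $k\ge2$, Millot and Pegon \cite{MP} obtained codimension three. We know of no earlier closed simply connected targets, for either energy, with arbitrarily large codimension.

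Our main result says that the topological obstruction is the only one that survives a good choice of embedding.

\begin{theorem}[Optimal regularity]\label{thm:main}
Let $k\ge2$ and let $N$ be a closed $(k-1)$-connected smooth manifold with $\dim N\ne4$. Then, for some $d$, there is a nonempty $C^\infty$-open set of embeddings $N\hookrightarrow\R^d$ with $k$-regular image. For such an embedding, all minimizing $1/2$-harmonic maps and all minimizing harmonic maps into $N$ are smooth if $n\le k$, and satisfy $\dim\sing(u)\le n-k-1$ if $n>k$.
\end{theorem}

There is no assumption on the boundary data or the energy. By openness, the image can be taken real analytic. For spheres, the four-sphere included, one can say more.

\begin{theorem}[Convex spheres]\label{thm:sphere}
For every $k\ge1$ there is a closed real analytic hypersurface $\Sigma^k\subset\R^{k+1}$ with positive principal curvatures which is $k$-regular.
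\end{theorem}

The codimension $k+1$ is the best possible.

\begin{proposition}[Sharpness]\label{prop:sharp}
Let $N\subset\R^d$ satisfy $\pi_k(N)\ne0$ for some $k\geq1$, and let $n\ge k+1$. Then there is a minimizing $1/2$-harmonic map $\R^n\to N$ which is singular along an $(n-k-1)$-plane. If $k\ge2$, there is also a minimizing harmonic map with this property.
\end{proposition}

Thus, when $\dim N\ne4$, the best codimension over all embeddings of $N$ is exactly
\[
1+\min\{k\ge1:\pi_k(N)\ne0\}.
\]
This holds for all $N$ in the $1/2$-harmonic case, and for all simply connected $N$ in the harmonic case. Dimension four is excluded only because we need a Morse function with one minimum, one maximum and all other indices in $[k,\dim N-k]$. The proof applies whenever such a function exists.

Combining these theorems with \cite{GJWXZ,NV} gives quantitative estimates. Let $r_u(x)$ be the largest $r\le1$ with $r\sup_{D_r(x)}|\nabla u|\le1$, and put $r_u=0$ on $\sing(u)$.

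\begin{theorem}[Global estimates]\label{thm:est}
Let $N\subset\R^d$ be given by Theorem \ref{thm:main} or \ref{thm:sphere}, and let $n\ge k+1$. If $u$ is a minimizing $1/2$-harmonic or minimizing harmonic map in $D_8$ with energy less than $\Lambda$, then
\[
\Vol\big(D_r(\{r_u<r\})\cap D_1\big)\le C(n,N,\Lambda)\,r^{k+1},\qquad 0<r<1 .
\]
In particular $\nabla u\in L^{k+1,\infty}(D_1)$. Moreover, $\sing(u)\cap D_1$ is $(n-k-1)$-rectifiable and has finite $\mathcal H^{n-k-1}$-measure.
\end{theorem}

We now describe the proof. Earlier results mostly exclude tangent maps by the second variation. We use the first variation, in the manner of the Kazdan--Warner obstruction \cite{KW}: a nonconstant cone cannot lie in a part of the target that carries an expanding tangent vector field. No closed manifold carries such a field everywhere, so minimizing cones must be kept away from the places where the field fails.

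For spheres, take a long cylinder over $\Sigma^{k-1}$ and close it with two nearly flat caps. In dimension $k$, the minimizing cones in the limiting half-cylinder lie in cross-sections. They stay away from the cap, since they could save energy by moving onto it. We then taper the cylinder slightly, and the first variation excludes them. For general $N$ we construct a similar model for each handle and join the models by expanding necks. This scheme recalls the surgery constructions for positive scalar curvature \cite{GL,Ga}. Unlike a curvature condition, however, $k$-regularity is not local in the target. What localizes it is a density bound that is uniform as the targets degenerate (Proposition \ref{prop:density}).

Section \ref{sec:analysis} develops the analysis for varying targets. Section \ref{sec:caps} treats caps and spheres, Section \ref{sec:handles} treats handles, and Section \ref{sec:proof} completes the proofs.

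\medskip
\textbf{Notations.} We write $D_r(x)$ for a ball in $\R^n$, and $D_r(A)$ for the $r$-neighborhood of a set $A$. The Poisson extension of $u$ to the upper half-space is $u^e$. Targets are smooth, properly embedded and without boundary. Convergence of targets means smooth convergence with multiplicity one on compact sets.

\section{Minimizing maps into varying targets}\label{sec:analysis}

\subsection{The two problems}
We treat two problems at once, with domains
\[
\text{(F)}\quad \X=\R^m\times[0,\infty),\ m\ge2,\qquad\qquad \text{(H)}\quad \X=\R^m,\ m\ge3 .
\]
In both cases $\R^m\subset\X$ and $\mu:=\dim\X\ge3$. Let $B_r(x)$ be the ball in $\X$ centered at $x\in\R^m$, and let $Q_r=\X\cap[-r,r]^\mu$. An $H^1_{\rm loc}$ map $U$ with values in $\R^d$ is \emph{admissible} for a target $M\subset\R^d$ if its trace $u$ on $\R^m$ lies in $M$ almost everywhere. In case (H), $u=U$. We call $U$ a \emph{minimizer} if no compactly supported admissible change lowers $\int|\nabla U|^2$. For closed $M$, a map $u$ is locally a minimizing $1/2$-harmonic map if and only if $u^e$ is a minimizer for (F) \cite[Section 3.2]{MP}.

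All statements below refer to either problem, and only to (F) when $m=2$. Our parameters need only be small or large enough, so one choice serves both problems.

For a minimizer, $\Theta(U,x,r)=r^{2-\mu}\int_{B_r(x)}|\nabla U|^2$ satisfies the monotonicity formula
\begin{equation}\label{eq:mono}
\Theta(U,x,r)-\Theta(U,x,\rho)=2\int_{B_r(x)\setminus B_\rho(x)}\frac{|(\bx-x)\cdot\nabla U|^2}{|\bx-x|^\mu}\,d\bx .
\end{equation}
A point $x\in\R^m$ is \emph{regular} if $\Theta(U,x,r)\to0$ as $r\to0$. Almost every point is regular. Let $\Min(M)$ be the set of \emph{nonconstant} minimizers on $\X$ with
\[
\Theta_\infty(U):=\lim_{r\to\infty}\Theta(U,x,r)<\infty .
\]
This limit does not depend on $x$. We say that $U\in\Min(M)$
\begin{itemize}
\item is a \emph{cone} if it is $0$-homogeneous;
\item is \emph{split} if it is invariant under the translations along some line in $\R^m$;
\item \emph{meets} $Z\subset M$ if $u(x)\in Z$ at some regular point $x$.
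\end{itemize}
For our targets $u$ is continuous near regular points (Lemma \ref{lem:eps}), so the last condition makes sense. A closed target is $m$-regular exactly when it has no cone for either problem.

For $0$-homogeneous maps $f,g$ on $\R^m$, put $\B(f,g)=\int_{\Sp^{m-1}}\langle\nabla f,\nabla g\rangle$ in case (H). In case (F) put
\[
\B(f,g)=\int_{\Sp^m_+}\langle\nabla f^e,\nabla g^e\rangle
=\frac{\gamma_m}2\iint_{\Sp^{m-1}\times\Sp^{m-1}}\langle f(x)-f(x'),g(x)-g(x')\rangle K(x,x'),
\]
where $K(x,x')=\int_0^\infty r^{m-1}|x-rx'|^{-m-1}dr$ is positive and symmetric. The second equality is Green's formula, with $(-\Delta)^{1/2}f$ written in polar coordinates. A cone has $\B(u,u)=(\mu-2)\Theta_\infty(U)>0$. In both cases, a Lipschitz map $Y:M\to\R^d$ satisfies $|\B(u,Y\circ u)|\le\Lip(Y)\B(u,u)$, and
\begin{equation}\label{eq:monotone}
\langle Y(p)-Y(p'),p-p'\rangle\ge c|p-p'|^2\ \text{ on }M\times M
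\quad\Longrightarrow\quad \B(u,Y\circ u)\ge c\,\B(u,u).
\end{equation}

\begin{lemma}[First variation]\label{lem:first}
Let $U$ be a cone for $M$, and let $Y$ be a smooth Lipschitz vector field on $\R^d$ tangent to $M$. Then $\B(u,Y\circ u)=0$. If $u$ has values in a compact set, it suffices that $Y$ be smooth near that set and tangent to $M$ at $u(x)$ for almost every $x$.
\end{lemma}

\begin{proof}
Let $\Phi_\tau$ be the flow of $Y$ and $\zeta\ge0$ a radial cutoff. Differentiate the energy of $\Phi_{\tau\zeta}(U)$ at $\tau=0$. Since $\nabla\zeta\cdot\nabla U=0$, we get $\int\zeta\langle\nabla U,\nabla(Y\circ U)\rangle=0$. This integral is a positive multiple of $\B(u,Y\circ u)$; in case (F) we use here that $U$ is harmonic. For the last statement, cut off $Y$ and replace it on $M$ by its tangential part.
\end{proof}

\subsection{Tame families and compactness}
Call $M$ \emph{truncatable} if there are maps $\R^d\to\R^d$, with uniformly bounded Lipschitz constants, which send $M$ into bounded subsets of $M$ and equal the identity on arbitrarily large balls. All noncompact targets below are truncatable, simply by truncating one or two linear coordinates. The constant $\ep_1=\ep_1(m)\in(0,1)$ in the next definition is fixed in Proposition \ref{prop:density}.

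\begin{definition}
A family $\mathcal F$ of targets in $\R^d$ is \emph{tame} if the following hold.
\begin{itemize}
\item[(T1)] Whenever $p_i\in M_i\in\mathcal F$, a subsequence of $M_i-p_i$ converges to a truncatable target which is connected, and simply connected in case (H).
\item[(T2)] There is $A$ such that for each $M\in\mathcal F$ one can find a closed convex set $G$ in some $\R^j$, and $(1+\ep_1)$-Lipschitz maps $\pi:\R^d\to\R^j$ and $\kappa:\R^j\to\R^d$, with
\[
\pi(M)\subset G,\qquad\kappa(G)\subset M,\qquad|\kappa\pi(p)-p|\le A\ \text{ on the convex hull of }M .
\]
\end{itemize}
\end{definition}

Translating the members of $\mathcal F$ preserves tameness. A closed target, together with a sequence converging to it in $C^\infty$, is tame if it is connected, and simply connected in case (H). One takes $G$ to be a point.

\begin{lemma}\label{lem:LC}
The members of a tame family have the following property with a uniform constant $A_1$.
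\begin{itemize}
\item[(L)] For $j=1$, and in case {\rm(H)} also for $j=2$, every Lipschitz map $f:\partial[0,1]^j\to M$ has an extension $[0,1]^j\to M$ with Lipschitz constant at most $A_1\Lip f$.
\end{itemize}
\end{lemma}

\begin{proof}
By (T1) the targets have tubular neighborhoods of uniform size. Let $\rho=\Lip f$. If $\rho$ is small, extend $f$ conically in $\R^d$ and project to $M$.

If $\rho$ stays in a compact subinterval of $(0,\infty)$, argue by contradiction. After translation, a sequence of counterexamples $f_i$ converges uniformly to a Lipschitz map into a limit target, and this map has a Lipschitz extension by (T1). Project the extension, and the linear homotopy from its boundary values to $f_i$, onto $M_i$. This gives extensions of the $f_i$ with bounded constants.

If $\rho$ is large, then $\kappa\pi f$ extends with constant $C\rho$, because $G$ is convex. We join $f$ to $\kappa\pi f$ across a collar of width $1/\rho$. Cut the collar into cells of size about $1/\rho$. Since $|\kappa\pi f-f|\le A$, the bounded case applies after rescaling, first to the edges and then to the squares.
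\end{proof}

The next lemma is a version of the grid constructions of Luckhaus \cite{Lu} and of Hardt and Lin \cite{HL}. Because of (L), the two maps need not be close.

\begin{lemma}[Gluing]\label{lem:glue}
Let $M$ satisfy {\rm(L)}, let $r<r'$, and let $U,V\in H^1(Q_{r'})$ be admissible. For every small $\ell>0$ there are a box $O$ with $Q_r\subset O\Subset Q_{r'}$ and an admissible $W$, equal to $U$ off $O$, such that
\[
\int_O|\nabla W|^2\le\int_O|\nabla V|^2+C\ell\int_{Q_{r'}\setminus Q_r}e,\qquad e:=|\nabla U|^2+|\nabla V|^2+\ell^{-2}|U-V|^2 .
\]
Here $C=C(m,A_1,r,r')$.
\end{lemma}

\begin{proof}
Take a translate of the cubical grid of mesh $\ell$. In case (F), place its horizontal hyperplanes at heights $0,z_0,z_0+\ell,\dots$ with $z_0\in(\ell,2\ell)$, and call the faces at height $0$ \emph{flat}. In case (H) no face is flat. By Fubini's theorem we can choose the grid so that $U$ and $V$ restrict to admissible $H^1$ maps with compatible traces on the non-flat faces $\sigma$ of positive dimension, and
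\[
\sum_{\sigma\subset Q_{r'}\setminus Q_r}\ell^{\mu-\dim\sigma}\int_\sigma e\le C\int_{Q_{r'}\setminus Q_r}e .
\]
There are at least $c/\ell$ disjoint shells around $Q_r$, each one cell thick. Choose one on which this sum is at most $C\ell\int e$. Put $W=V$ on and inside its inner boundary, and $W=U$ on and outside its outer boundary. We fill the remaining faces in order of dimension.

Each remaining edge $\sigma$ joins an inner vertex $a$ to an outer vertex $b$, and $\ell^{-1}|V(a)-U(b)|^2\le C\int_\sigma e$. If $\sigma$ is flat, the integral is taken instead over the other three sides of the vertical square above it. Fill $\sigma$ by (L) if it lies in $\R^m$, and linearly otherwise.

On each remaining non-flat face $\sigma$ we extend $W$ so that
\begin{equation}\label{eq:cell}
\int_\sigma|\nabla W|^2\le C\ell\int_{\partial\sigma}|\nabla W|^2,
\end{equation}
where a flat facet is omitted on the right when $\dim\sigma\ge3$. If $\dim\sigma=2$, use the harmonic extension in case (F). In case (H), deform the parametrization of the boundary loop linearly to constant speed across a collar, and then use (L). If $\dim\sigma\ge3$, extend $0$-homogeneously from the center of $\sigma$, or from the center of its flat facet if it has one. The trace on that facet then lies in $M$. Summing \eqref{eq:cell} proves the lemma.
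\end{proof}

\begin{lemma}[Compactness]\label{lem:compact}
Let $M_i$ satisfy {\rm(L)} uniformly and converge to a truncatable $M$. Let $U_i$ be minimizers for $M_i$, bounded in $H^1(Q_{r'})$. Then a subsequence converges in $H^1(Q_r)$, for every $r<r'$, to a minimizer for $M$.
\end{lemma}

\begin{proof}
Let $U$ be a weak limit; it is admissible for $M$. Compose the truncations of $M$ with diffeomorphisms close to the identity, and take a diagonal sequence. This gives uniformly Lipschitz maps $T_i:\R^d\to\R^d$ with $T_i(M)\subset M_i$ and $T_i\to\mathrm{id}$ in $C^1_{\rm loc}$.

Let $V$ be admissible for $M$ and equal to $U$ off $Q_r$. Then $T_i\circ V\to V$ in $H^1$ by dominated convergence. For $r<r''<r'$, Lemma \ref{lem:glue} applied to $U_i$ and $T_i\circ V$ gives
\[
\limsup_{i\to\infty}\int_{Q_r}|\nabla U_i|^2\le\int_{Q_{r''}}|\nabla V|^2+C\ell .
\]
Let $\ell\to0$ and then $r''\to r$. This proves minimality, and the choice $V=U$ proves strong convergence.
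\end{proof}

\begin{lemma}[$\ep$-regularity]\label{lem:eps}
For a tame family there are $\ep_0,C>0$ with the following property. If $U$ is a minimizer in $B_r(x)$ and $\Theta:=\Theta(U,x,r)\le\ep_0$, then for $y,y'\in B_{r/2}(x)\cap\R^m$ and $\rho\le r/2$,
\[
\Theta(U,y,\rho)\le C\Theta\rho/r,\qquad |u(y)-u(y')|^2\le C\Theta|y-y'|/r .
\]
\end{lemma}

\begin{proof}
Let $U_i$ be minimizers with $\lambda_i^2=\Theta(U_i,0,1)\to0$. Let $p_i\in M_i$ be nearest to the mean of $u_i$ on the unit ball. By the Poincar\'e and trace inequalities, $(U_i-p_i)/\lambda_i$ is bounded in $H^1(B_1)$. The targets $(M_i-p_i)/\lambda_i$ satisfy (L) uniformly and subconverge to a linear subspace. By Lemma \ref{lem:compact}, the maps subconverge strongly near $0$ to a harmonic function. In case (F) its components satisfy Dirichlet or Neumann conditions. Hence, for some $\theta=\theta(m)\in(0,1)$, we have $\Theta(U,0,\theta)\le\theta\,\Theta(U,0,1)$ whenever $\Theta(U,0,1)$ is small enough. Iteration and Campanato's criterion finish the proof.
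\end{proof}

\subsection{A uniform density bound}

\begin{proposition}\label{prop:density}
If $\ep_1=\ep_1(m)$ is small enough, then for every tame family $\mathcal F$ there is $\Lambda_0$ such that
\[
\ep_0<\Theta_\infty(U)\le\Lambda_0\qquad\text{for all }M\in\mathcal F\text{ and }U\in\Min(M).
\]
\end{proposition}

\begin{proof}
Write $\Theta=\Theta_\infty(U)$. We first note that $U$ has values in the closed convex hull of the values of $u$. In case (F), let $l$ be an affine function with $l(u)\le0$. Extended by zero, $l(U)_+$ is subharmonic on $\R^{m+1}$. Its mean square on every ball centered at $0$ is at most $C\Theta$, by the Poincar\'e inequality, so it is bounded. Averaging over large balls shows that it is at most half its supremum. Hence it vanishes.

If $\Theta\le\ep_0$, then $u$ is constant by Lemma \ref{lem:eps} with $r\to\infty$, and so $U$ is constant. This proves the lower bound.

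For the upper bound, use \eqref{eq:mono} to rescale $U$ so that
\[
\Theta(U,0,1/2)\ge\Theta/2,\qquad\int_{B_1\setminus B_{1/2}}|\partial_rU|^2\le1 .
\]
Let $b=\pi\circ U$, and let $b_0\in G$ be the mean of $\pi\circ u$ on the unit ball of $\R^m$. Then $\int_{B_1}|b-b_0|^2\le C\Theta$. Let $\zeta$ be a radial cutoff in $B_1$, equal to $1$ on $B_{1/2}$. For $\tau\in(0,1)$ the map
\[
V=\kappa\big(b+\tau\zeta(b_0-b)\big)
\]
is admissible, and $|V-U|\le A$ off $Q_1$. On any box $Q_1\subset O\subset Q_2$,
\[
\int_O|\nabla V|^2\le(1+\ep_1)^4\int_O(1-\tau\zeta)|\nabla U|^2+C\sqrt\Theta+C\tau^2\Theta .
\]
Minimality and Lemma \ref{lem:glue} now give
\[
c\tau\Theta\le C(\tau^2+\ep_1)\Theta+C\sqrt\Theta+C'\big(\ell\Theta+A^2/\ell\big).
\]
Here $c$ and $C$ depend only on $m$, while $C'$ depends also on $A_1$. Choose $\tau=\tau(m)$ and $\ep_1=\ep_1(m)$ with $C(\tau^2+\ep_1)\le c\tau/2$, and then $\ell$ with $C'\ell\le c\tau/4$. This bounds $\Theta$.
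\end{proof}

One consequence is that $m$-regularity of a closed target, assumed simply connected if $m\ge3$, is a $C^\infty$-open condition. Indeed, cones for a converging sequence of targets would subconverge to a cone for the limit. The next lemma is the substitute for this argument when the limit is not compact.

\begin{lemma}[Transfer]\label{lem:transfer}
Let $M_i$ be translates of members of a tame family, converging to $M$. Let $U_i\in\Min(M_i)$, and suppose that $u_i(x_i)\to p\in M$ at regular points $x_i$. Assume that no split element of $\Min(M)$ meets $\{p\}$. Then:
\begin{itemize}
\item[(i)] $U_i$ is not split for large $i$.
\item[(ii)] If the $U_i$ are cones, a subsequence converges in $H^1_{\rm loc}$ to a cone $U$ for $M$ which meets $\{p\}$. If $U$ is regular off the origin, then so is $U_i$ for large $i$, and $u_i\to u$ uniformly.
\end{itemize}
\end{lemma}

\begin{proof}
Choose $r_i$ with $\Theta(U_i,x_i,r_i)=\ep_0$, and put $V_i=U_i(x_i+r_i\,\cdot)$. By Lemma \ref{lem:eps} the traces $v_i$ are equicontinuous near $0$. By Proposition \ref{prop:density} the $V_i$ are then bounded in $H^1_{\rm loc}$. A subsequence converges strongly to some $V\in\Min(M)$, which is regular at $0$ and has $v(0)=p$. So $V$ is not split. Since limits of split maps are split, (i) follows.

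If $U_i$ is a cone, then $V_i$ is homogeneous about $y_i=-x_i/r_i$. If $|y_i|\to\infty$, then $V$ is split. So we may assume that $y_i\to y$, and then $U_i=V_i(y_i+\cdot)\to V(y+\cdot)$. The last assertion follows from strong convergence and Lemma \ref{lem:eps}, applied along $\Sp^{m-1}$.
\end{proof}

\section{Caps and convex spheres}\label{sec:caps}

\subsection{Cones in products of caps}
Fix a continuous concave function $a:[0,\infty)\to[\frac12,1]$, smooth on $(0,\infty)$, with $a(0)=\frac12$, $a'>0$ on $(0,1)$, and $a=1$ on $[1,\infty)$. We require its graph to join the segment $\{0\}\times[0,\frac12]$ smoothly. Integrating $(a'^2)'=2a'a''$ gives
\begin{equation}\label{eq:a}
a'^2\le C(1-a)\qquad\text{on }[\tfrac12,1].
\end{equation}
Let $\Sigma$ be a closed smooth convex hypersurface enclosing the origin, with gauge function $|\cdot|_\Sigma$. For $\eta\in(0,1)$, the \emph{cap} over $\Sigma$ is the smooth convex hypersurface
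\[
\partial\big\{(s,y):s\ge0,\ |y|_\Sigma\le a(s/\eta)\big\}.
\]
For $s\ge\eta$ it coincides with the \emph{cylinder} $\R\times\Sigma$.

Fix $\sigma_0\in(0,\frac1{10})$ with $(1-3\sigma_0)^{-1}\le1+\ep_1$, and two hypersurfaces $\Sigma_1,\Sigma_2$ as above. For $\sigma\in[0,\sigma_0]$ put $n_1=(-\sigma,1)$ and $n_2=(\sigma,1)$. A \emph{model} is a target
\[
P=\big\{(b,y_1,y_2):b\in\R^2,\ (\langle b,n_i\rangle,y_i)\in C_i\text{ for }i=1,2\big\},
\]
where $C_i$ is the cap or the cylinder over $\Sigma_i$, and $\sigma=\sigma_0$ if both are caps. Limits of translates of models are translates of models. If $\dim\Sigma_i\ge m-1$, the models with a given $\eta$ form a tame family. In (T2) one takes $\pi=b$, $G=\pi(P)$ and $\kappa(b)=(b+(0,1),y_1^0,y_2^0)$, with fixed $y_i^0\in\Sigma_i$.

\begin{proposition}\label{prop:model}
Suppose that $\Sigma_1$ and $\Sigma_2$ are $(m-1)$-regular and have dimension at least $m-1$. If $\eta$ is small enough, every model $P$ has the following properties.
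\begin{itemize}
\item[(i)] Every cone for $P$ is regular off the origin and has the form $(b_0,U_1,U_2)$ with $b_0$ constant. If $U_i$ is nonconstant and $C_i$ is a cap, then $\langle b_0,n_i\rangle>2\eta$.
\item[(ii)] No element of $\Min(P)$ is split.
\end{itemize}
The same holds for a single cap or cylinder, with $b\in\R$, $n_1=1$ and the second factor omitted.
\end{proposition}

\begin{proof}
\textbf{Step 1.} \emph{The component $b$ of a cone is constant.} The set $P$ is the transversal intersection of two convex hypersurfaces. Their outer unit normals have the form
\[
\nu_1=(-\alpha_1\hat n_1,\xi_1,0),\qquad\nu_2=(-\alpha_2\hat n_2,0,\xi_2),\qquad \hat n_i=n_i/|n_i| .
\]
Here $0\le\alpha_i\le1$, and $\alpha_i=0$ for a cylinder. We claim that there are two independent vectors $e\in\R^2$ whose tangential parts are
\begin{equation}\label{eq:tangent}
e^\top=e+\beta_1\nu_1+\beta_2\nu_2\qquad\text{with }\beta_1,\beta_2\ge0 .
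\end{equation}
Let $\gamma=\langle\hat n_1,\hat n_2\rangle\in(0,1]$ and $c=\langle\nu_1,\nu_2\rangle=\gamma\alpha_1\alpha_2<1$. For $e=\hat n_1$, the equations $\langle e^\top,\nu_i\rangle=0$ give
\[
\beta_1=\frac{\alpha_1(1-\gamma^2\alpha_2^2)}{1-c^2}\ge0,\qquad\beta_2=\frac{\gamma\alpha_2(1-\alpha_1^2)}{1-c^2}\ge0 .
\]
The case $e=\hat n_2$ is symmetric. If $\sigma=0$, the vector $(1,0)$ is tangent to $P$ and serves as the second vector. This proves the claim.

Let $\psi=2+\arctan$. By convexity, $\langle\nu_i(p),p-p'\rangle\ge0$ for all $p,p'\in P$. So the field $\psi(\langle p,e\rangle)(\beta_1\nu_1+\beta_2\nu_2)$ satisfies the hypothesis of \eqref{eq:monotone} with constant zero. Put $f=\langle u,e\rangle$. Lemma \ref{lem:first} and \eqref{eq:tangent} give
\[
0=\B\big(u,\psi(f)\,e^\top(u)\big)\ge\B\big(f,\psi(f)\big).
\]
Since $\psi'>0$, the function $f$ is constant.

\textbf{Step 2.} \emph{Cones avoid the caps.} Suppose that $C_1$ is a cap, $U_1$ is nonconstant, and $s=\langle b_0,n_1\rangle\le2\eta$. Choose $e_*\in\R^2$ with $\langle e_*,n_1\rangle=1$ and $|e_*|\le1/\sigma_0$, and with $\langle e_*,n_2\rangle=0$ if $C_2$ is a cap. Moving $b$ in the direction $e_*$ changes the first height without affecting the second constraint.

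If $s<\eta$, replace $U_1$ by $(1-\tau\zeta)U_1$, where $\zeta$ is a radial cutoff. For $s=0$ this is admissible. For $0<s<\eta$ it becomes admissible after a change of $b$ of size $O(\tau)$ in $C^1$, because $a'(s/\eta)>0$. The energy changes by $-2\tau\int\zeta|\nabla U_1|^2+O(\tau^2)$, which contradicts minimality.

If $\eta\le s\le2\eta$, then $U_1$ is a cone for $\Sigma_1$. So $\Theta_\infty(U_1)>\ep_0$, where $\ep_0$ is the constant of $\Sigma_1$ and does not depend on $\eta$. For $\theta\in(0,1)$, let $\omega(r)=1-\theta(\frac12-r)$ on $[0,\frac12]$ and $\omega=s/\eta$ on $[1,\infty)$, with $\omega$ affine in between. Put $\alpha=a\circ\omega$. With $r=|\bx|$, the map
\[
\big(b_0+(\eta\omega-s)e_*,\ \alpha U_1,\ U_2\big)
\]
is an admissible competitor. By \eqref{eq:a}, $|\alpha'|^2\le C\theta^2(1-\alpha)$. Since $U_1$ is bounded and homogeneous, the energy changes by at most
\[
(C\theta^2-\ep_0)\int_0^{1/2}(1-\alpha)\,r^{\mu-1}dr+C\eta^2\sigma_0^{-2},
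\]
with $C$ independent of $\theta$ and $\eta$. Choosing first $\theta$ and then $\eta$ small makes this negative, a contradiction.

\textbf{Step 3.} Each nonconstant $U_i$ is therefore a cone for $\Sigma_i$. By Theorem \ref{thm:known} it is smooth off the origin, and (i) follows.

Suppose that $U\in\Min(P)$ is split. Let $\rho_j\to\infty$, and let $p_j\in P$ be nearest to the mean of $u$ on the ball of radius $\rho_j$. By Lemma \ref{lem:compact} and \eqref{eq:mono}, the maps $U(\rho_j\,\cdot)-p_j$ subconverge to a split cone for a translate of a model. Such a cone is singular along a line, which contradicts (i).
\end{proof}

\subsection{Proof of Theorem \ref{thm:sphere}}
Let $\Sigma^1$ be the unit circle. Suppose that $\Sigma=\Sigma^{m-1}$ has been constructed, and take $\eta$ from Proposition \ref{prop:model}. For integers $L\ge3$ consider
\[
\partial\Big\{(s,y):0\le s\le L,\ |y|_\Sigma\le\min\big\{a(s/\eta),a((L-s)/\eta)\big\}\Big\}.
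\]
Let $N_L$ be its image under the projective map $(s,y)\mapsto(s,y)/(1-\delta s)$, where $\delta=L^{-2}$. Then $N_L$ is a closed smooth convex hypersurface. The image of the cylindrical part consists of points $(t,(1+\delta t)y)$ with $y\in\Sigma$. Hence the field
\[
Y(p)=p+(1/\delta,0)
\]
is tangent to this part of $N_L$.

The family $\{N_L\}$ is tame. As $L\to\infty$, its pointed limits are translates of the cap, the reflected cap and the cylinder. For (T2), let $\pi$ be the first coordinate and $G=\pi(N_L)$. A meridian joining the two ends has length at most $|G|+C$. Let $\kappa$ parametrize it by arc length on $G$, and extend $\kappa$ by constants.

Suppose that $N_L$ has a cone $U_L$ for infinitely many $L$. Translate in the first coordinate so that the value of $u_L$ at some regular point stays bounded. By Lemma \ref{lem:transfer} and Proposition \ref{prop:model}, the $u_L$ subconverge uniformly to a map into a single cross-section. In the case of a cap, its height is greater than $2\eta$. So, for large $L$, the field $Y$ is tangent to $N_L$ at all values of $u_L$. Lemma \ref{lem:first} gives $\B(u_L,u_L)=0$, a contradiction.

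Thus $N_L$ is $m$-regular for large $L$. It is a $C^\infty$ limit of real analytic hypersurfaces with positive principal curvatures, and by openness we may take one of them as $\Sigma^m$.\qed

\section{Models for handles}\label{sec:handles}

In this section $m=k\ge2$. We write points of $\R\times\R^D$ as $(t,w)$.

\begin{definition}
A \emph{block} is a tame target $\Gamma\subset\R\times\R^D$, on which $t$ is proper and $w$ is bounded, together with a compact set $Z\subset\Gamma$ such that:
\begin{itemize}
\item[(B0)] $\partial_t$ is tangent to $\Gamma$ at every point off $Z$.
\item[(B1)] No split element of $\Min(\Gamma)$ meets $Z$.
\item[(B2)] Every cone meeting $Z$ is regular off the origin, and its trace lies in a set $\{z_0\}\times F$ near which $\Gamma$ coincides with a product $M'\times F$. Here the coordinates are divided into two groups $(z,y)$ with $t$ in the first, $F$ is a closed submanifold, and $dt\ne0$ on $T_{z_0}M'$.
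\end{itemize}
\end{definition}

By (B0), a block coincides with cylinders $\R\times\Gamma_\pm$ for large $\pm t$. Dilations, the reflection $t\mapsto-t$ and the addition of zero coordinates preserve blocks. For $q\ge k$, the cap over $\Sigma^{q-1}$ with small $\eta$ is a block, with $t=s$ and $Z=\{s\le\eta\}$. Indeed, by Proposition \ref{prop:model} no cone meets $Z$ and no minimizer in $\Min(\Gamma)$ is split.

The next lemma shows that a slight taper destroys the cones allowed by (B2).

\begin{lemma}[Tapering]\label{lem:drift}
Let $M_i'\to M'$ smoothly near $z_0\in M'$, let $F$ be closed, and let $\rho_i\to1$ and $0\le\delta_i\to0$. Suppose that, in a fixed neighborhood of $\{z_0\}\times F$,
\[
M_i=\big\{(z,\rho_ie^{\delta_it(z)}f):z\in M_i',\ f\in F\big\}.
\]
Let $U_i$ be cones for $M_i$ with traces $(z_i,y_i)$. Suppose that they converge in $H^1_{\rm loc}$ to a nonconstant map with trace $(z_0,y)$, where $y$ has values in $F$, and that the traces converge uniformly. Then, for large $i$:
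\begin{itemize}
\item[(i)] if $\delta_i=0$, then $z_i$ is constant;
\item[(ii)] if $dt\ne0$ on $T_{z_0}M'$, then $\delta_i=0$.
\end{itemize}
\end{lemma}

\begin{proof}
If $Y$ is tangent to $M_i'$, then $(Y(z),\delta_i\,dt(Y(z))\,y)$ is tangent to $M_i$. Lemma \ref{lem:first} gives
\begin{equation}\label{eq:drift}
\B(z_i,Y\circ z_i)+\delta_i\B(y_i,g_iy_i)=0,\qquad g_i:=dt(Y\circ z_i).
\end{equation}
First let $Y$ be the tangential part of $z-z_i^0$, where $z_i^0\in M_i'$ is nearest to $z_0$. On the image of $z_i$, the map $Y(z)-z$ has Lipschitz constant $o(1)$. So the first term in \eqref{eq:drift} is $(1+o(1))\B(z_i,z_i)$. Moreover, $g_i\to0$ uniformly and $\B(g_i,g_i)\le C\B(z_i,z_i)\to0$. Hence $\B(y_i,g_iy_i)\to0$, and
\[
\B(z_i,z_i)\le o(1)\,\delta_i .
\]
This proves (i). For (ii), take $Y=\nabla t/|\nabla t|^2$, with the gradient taken on $M_i'$. Then $g_i=1$, and \eqref{eq:drift} gives
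\[
\delta_i\B(y_i,y_i)\le C\B(z_i,z_i)\le o(1)\,\delta_i .
\]
Since $\B(y_i,y_i)\to\B(y,y)>0$, we must have $\delta_i=0$.
\end{proof}

\begin{proposition}\label{prop:handle}
Let $W$ be a $q$-dimensional elementary cobordism of index $\lambda$, where $k\le\lambda\le q-k$. Suppose that $\partial_-W$ is connected, and simply connected if $k\ge3$. Then there is a block $\Gamma$ such that, for large $T$, the cobordism $\Gamma\cap\{|t|\le T\}$ is diffeomorphic to $W$.
\end{proposition}

\begin{proof}
Put $p_1=\lambda-1$, $p_2=q-\lambda-1$ and $\Sigma_i=\Sigma^{p_i}$. Since $p_i\ge k-1$, Proposition \ref{prop:model} applies and provides caps $C_1,C_2$.

\textbf{Step 1.} \emph{Construction.} Let $E$ be $\partial_-W$ with the interior of the attaching region $\Sp^{p_1}\times D^{p_2+1}$ removed. The attaching sphere has codimension $p_2+1\ge k$. Hence $E$, $\partial_+W$ and $W$ are connected, and simply connected if $k\ge3$. Identify $\partial E$ with $\Sigma_1\times\Sigma_2$ by radial projection. Embed $E$ in a half-space with coordinates $(h,y_1,y_2,y_3)$, $h\ge0$, so that
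\[
E\cap\{h\le1\}=[0,1]\times\Sigma_1\times\Sigma_2\times\{0\}
\]
is a collar of $\partial E$. Let $E_R$ be $E$ translated by $R$ in the $h$ direction.

Choose an odd smooth function $g_0$ with $0\le g_0'\le1$, equal to the identity on $[-\frac12,\frac12]$ and constant on $[1,\infty)$. For integers $R\ge10/\sigma_0$ put $g(t)=\sigma_0Rg_0(t/R)$ and
\begin{gather*}
\Gamma_R=(\R\times E_R)\cup\big\{(t,h,y_1,y_2,0):h\le R,\ (h-g(t),y_1)\in C_1,\ (h+g(t),y_2)\in C_2\big\},\\
Z_R=\Gamma_R\cap\{|t|\le R,\ h\le\sigma_0R+1\}.
\end{gather*}
Write $s_1=h-g(t)$ and $s_2=h+g(t)$. Where both $s_i\le1$ we have $g(t)=\sigma_0t$, and $\Gamma_R$ is a linear image of $C_1\times C_2$. Elsewhere at least one factor is cylindrical. So $\Gamma_R$ is smooth, and (B0) holds.

\textbf{Step 2.} \emph{Diffeomorphism type.} Identify $C_i$ with $\R^{p_i+1}$ so that meridians become rays and $s_i$ becomes a radial function. Denote the new coordinates by $\xi_i$. Then $O(p_1+1)\times O(p_2+1)$ acts on $\Gamma_R\cap\{h\le R\}$ and preserves $t$. The critical set of $t$ is $\{s_1=s_2=0\}$, and near it $t=(s_2-s_1)/(2\sigma_0)$.

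Add to $t$ a small multiple of $|\xi_2|^2-|\xi_1|^2$, cut off invariantly near this set. The result is a Morse function with one critical point, of index $\lambda$. Choose an invariant gradient-like field that equals $\partial_t$ near $\R\times E_R$. The lower boundary is $E\cup(\Sp^{p_1}\times D^{p_2+1})=\partial_-W$. By invariance, the attaching sphere is $\Sp^{p_1}\times\{0\}$ with the product framing. These data determine the elementary cobordism \cite[Theorem 3.13]{Mi}, which is therefore $W$.

\textbf{Step 3.} \emph{The family $\{\Gamma_R\}$ is tame.} Consider pointed limits as $R\to\infty$. If $R-h\to\infty$ at the base points, the limit is a translate of a model, with $\sigma=\lim g'(t)$. Note here that $\sigma=\sigma_0$ if both $s_i$ stay bounded. Otherwise the limit is the product of $\R$ with the union of $E$ and a half-infinite collar. For fixed $R$ the limits are translates of $\Gamma_R$ and the cylinders over its ends. This proves (T1).

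For (T2), put $\chi(\tau)=\min\{1,(1-\tau)_+\}$ and
\[
\Psi(t,h)=\big(t,\ h+\chi(h/R)(|g(t)|+1)\big).
\]
Then $\Lip(\Psi-\mathrm{id})\le3\sigma_0$, so $\Psi$ and $\Psi^{-1}$ are $(1+\ep_1)$-Lipschitz. Also, $\Psi$ maps $\R\times[0,R]$ onto $\{|g(t)|+1\le h\le R\}$, where both factors are cylindrical. Let $h_0=\max_Eh$. Let $\vartheta:\R\to\R$ collapse $[-1,0]$ to $0$ and $[R,R+h_0]$ to $R$, with slope one elsewhere. Then
\[
G=\R\times[-1,R+h_0],\qquad\pi=\Psi^{-1}(t,h),\qquad\kappa(t,h)=\big(\Psi(t,\vartheta(h)),y_1^0,y_2^0,0\big)
\]
satisfy (T2), with $A$ independent of $R$.

\textbf{Step 4.} \emph{Conditions {\rm(B1)} and {\rm(B2)} hold for large $R$.} We argue by contradiction along a sequence $R\to\infty$. At points of $Z_R$ we have $R-h\to\infty$. So, after translations in $(t,h)$, the limit target is a model. Lemma \ref{lem:transfer}(i) and Proposition \ref{prop:model}(ii) give (B1).

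By Lemma \ref{lem:transfer}(ii), cones $U_R$ meeting $Z_R$ subconverge to a cone $(b_0,U_1,U_2)$ as in Proposition \ref{prop:model}(i). They are regular off the origin, and their traces converge uniformly. Let $F$ be the product of those $\Sigma_i$ for which $U_i$ is nonconstant, and let $z$ collect the remaining coordinates. The heights of the factors in $F$ exceed $2\eta$. So near the limit cone, $\Gamma_R$ is a product $M_R'\times F$.

If $F=\Sigma_1\times\Sigma_2$, then $M_R'$ is a piece of the $(t,h)$-plane. Otherwise one of the fields $\partial_t\pm g'(t)\partial_h$ is tangent to $M_R'$. In either case $dt\ne0$ on $M_R'$. By Lemma \ref{lem:drift}(i), the $z$-component of $U_R$ is constant for large $R$. This proves (B2).
\end{proof}

\section{Proof of the main results}\label{sec:proof}

\subsection{Proof of Theorem \ref{thm:main}}
Let $q=\dim N$. Increasing $k$ if necessary, we may assume that $\pi_k(N)\ne0$. By the Hurewicz theorem and Poincar\'e duality, either $q\ge2k$, or $q=k$ and $N$ is a homotopy sphere. Since $q\ne4$, there is a Morse function on $N$ with one minimum, one maximum, and all other indices in $[k,q-k]$. In the first case this is \cite[Theorem C]{Sm}. In the second it is classical for $q=2$, follows from Perelman's theorem \cite{MT} for $q=3$, and is in \cite[Section 9]{Mi} for $q\ge5$.

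Thus $N$ consists of a disk, elementary cobordisms $W_1,\dots,W_J$, and a second disk, glued in this order. By induction, the regular level sets are connected, and simply connected if $k\ge3$. Represent the pieces by blocks $(\Gamma^j,Z^j)$, $0\le j\le J+1$, in a common space $\R\times\R^D$ with $D\ge2q$. For the disks we use a cap and a reflected cap, and for the $W_j$ we use Proposition \ref{prop:handle}.

\textbf{Step 1.} \emph{Expanding necks.} Any two embeddings of a closed $(q-1)$-manifold in $\R^D$ are ambient isotopic. So the gluing map $\Gamma^j_+\to\Gamma^{j+1}_-$ is induced by the time-one flow of a compactly supported field $f_j(\tau,w)$ that vanishes for $\tau\notin[\frac13,\frac23]$.

Let $\varphi$ be the square of a function in $C_c^\infty(0,1)$, with $\varphi\ge1+2\max_j\sup|D_wf_j|$ on $[\frac13,\frac23]$. Starting from $\rho_0=1$, define
\[
\rho_j(\tau)=\rho_j\exp\int_0^\tau\varphi,\qquad\rho_{j+1}=\rho_j(1),\qquad
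v_j(\tau,w)=\varphi(\tau)w+\rho_j(\tau)f_j\big(\tau,w/\rho_j(\tau)\big).
\]
The flow of $v_j$ carries $\rho_j\Gamma^j_+$ to $\rho_{j+1}\Gamma^{j+1}_-$ by the rescaled gluing map. For bounded $w$,
\begin{equation}\label{eq:v}
\langle D_wv_j\,\xi,\xi\rangle\ge\tfrac12\varphi|\xi|^2,\qquad|v_j|+|D_wv_j|+|\partial_\tau v_j|^2\le C\varphi .
\end{equation}
The $j$-th \emph{neck} is the submanifold swept out by this flow when $\tau=\theta(t-t_j)$. Here $t_j$ is its starting level, and $\theta\in(0,1)$ will be fixed below.

Place the noncylindrical parts of the blocks $\rho_j\Gamma^j$ and the necks alternately along the $t$-axis, starting at $t=0$. Join consecutive pieces by cylinders of length $L$. The result is diffeomorphic to $N$. On it $0\le t\le T_L=O(L)$, and $w$ is bounded independently of $\theta$ and $L$. On the $t$-interval of the $j$-th neck put
\[
v(t,w)=\theta v_j(\theta(t-t_j),w),\qquad\beta(t)=\theta\varphi(\theta(t-t_j)),
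\]
and put $v=0$ and $\beta=0$ elsewhere. By (B0), the field $(1,v)$ is tangent off the copies of the $Z^j$.

\textbf{Step 2.} \emph{Tapering.} Let $\delta=L^{-2}$. Let $N_L$ be the image of this submanifold under $(t,w)\mapsto(t,e^{\delta t}w)$, and let $Z_L$ be the image of the union of the copies of the $Z^j$. Note that $e^{\delta T_L}\to1$. The field
\[
Y=e^t(1,\tilde v),\qquad\tilde v(t,w)=\delta w+e^{\delta t}v(t,e^{-\delta t}w),
\]
is tangent to $N_L$ off $Z_L$. We estimate it on a convex set $[0,T_L]\times\{|w|\le C_0\}$ containing $N_L$. For large $L$, \eqref{eq:v} gives
\[
\langle D_w\tilde v\,\xi,\xi\rangle\ge(\delta+\tfrac12\beta)|\xi|^2,\qquad|\tilde v+\partial_t\tilde v|^2\le C(\delta^2+\theta\beta),
\]
with $C$ independent of $\theta$ and $L$. Hence, for $(\xi_0,\xi)\in\R\times\R^D$,
\begin{align*}
e^{-t}\big\langle DY(\xi_0,\xi),(\xi_0,\xi)\big\rangle
&=\xi_0^2+\xi_0\langle\tilde v+\partial_t\tilde v,\xi\rangle+\langle D_w\tilde v\,\xi,\xi\rangle\\
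&\ge\tfrac12\xi_0^2+\big(\delta+\tfrac12\beta-C\delta^2-C\theta\beta\big)|\xi|^2 .
\end{align*}
Fix $\theta$ with $C\theta\le\frac12$. For large $L$ the right side is at least $\frac\delta2(\xi_0^2+|\xi|^2)$. By \eqref{eq:monotone}, every cone $U$ for $N_L$ satisfies
\[
\B(u,Y\circ u)\ge\tfrac\delta2\B(u,u)>0 .
\]
If $U$ did not meet $Z_L$, then $Y$ would be tangent at almost every value of $u$, contradicting Lemma \ref{lem:first}. So every cone for $N_L$ meets $Z_L$.

\textbf{Step 3.} \emph{No cone meets $Z_L$.} The family $\{N_L\}$, indexed by large integers $L$, is tame. As $L\to\infty$, its pointed limits are translates of blocks, of necks with two cylindrical ends, and of cylinders. Condition (T2) holds with $\pi=t$, as in the proof of Theorem \ref{thm:sphere}, because $N_L$ contains a path of length at most $T_L+C$ from $t=0$ to $t=T_L$.

Suppose that $N_L$ has a cone $U_L$ for infinitely many $L$. Along a subsequence, these cones meet the part of $Z_L$ coming from one block. After translation in $t$, the targets converge to $\rho_j\Gamma^j$. By (B1) and Lemma \ref{lem:transfer}, the $U_L$ subconverge to a cone for this block which meets $\rho_jZ^j$. By (B2), the limit is regular off the origin and its trace lies in $\{z_0\}\times F$, with $dt\ne0$ on $T_{z_0}M'$. In particular the traces converge uniformly.

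Near $\{z_0\}\times F$, the translates of $N_L$ have the form required in Lemma \ref{lem:drift}, with $\delta_i=L^{-2}>0$. This contradicts part (ii) of that lemma.

Hence $N_L$ is $k$-regular for large $L$. Openness was noted after Proposition \ref{prop:density}, and the regularity statement follows from Theorem \ref{thm:known}.\qed

\subsection{Proof of Proposition \ref{prop:sharp}}
Let $m=k+1$, let $\psi:\Sp^k\to N$ be smooth and not null-homotopic, and put $g(x)=\psi(x/|x|)$. It suffices to find a minimizer in dimension $m$ with a singular point. A tangent map there is a cone, and we extend it trivially in the other $n-m$ variables.

For (H), minimize in the unit ball with boundary values $\psi$. The minimizer is smooth near the boundary \cite{SU2}, so it has an interior singularity.

For (F) we work in a slab, to avoid questions of boundary regularity. For large $\rho$, let $U$ minimize the Dirichlet energy on $D_{2\rho}\times(0,1)$ among maps with bottom trace in $N$ and top trace $\min\{1,|x|\}g(x)$. Comparison with $\min\{1,|x|/z\}g(x)$ shows that the energy is at most $C\rho^m$.

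Fix $x_0$ with $|x_0|=\rho$. For $1\le r\le c\rho$, let $e(r)$ be the energy of $U$ in the column $(x_0+[-r,r]^m)\times(0,1)$. Replace $U$ by $g$ in this column. Join the two maps across one shell of mesh about $1/10$ as in Lemma \ref{lem:glue}, keeping the values $g$ on the top. We have $|\nabla g|\le C/\rho$ there, and $\int_0^1|U-g|^2dz\le\int_0^1|\partial_zU|^2dz$. So minimality gives
\[
e(r+1)\le C\big(e(r+1)-e(r)\big)+Cr^m\rho^{-2}.
\]
Thus $e(r)\le(1-1/C)\,e(r+1)+r^m\rho^{-2}$. Iterating, we find that $e(1)\to0$ as $\rho\to\infty$, uniformly in $x_0$. By Lemma \ref{lem:eps}, $u$ is then uniformly close to $g$ on $\partial D_\rho$. Its restriction to this sphere is not null-homotopic, so $u$ has a singular point in $D_\rho$.\qed

\subsection{Proof of Theorem \ref{thm:est}}
Let $U=u^e$ in the $1/2$-harmonic case and $U=u$ in the harmonic case. Recall that $u$ is $(j,\ep)$-symmetric on $D_s(x)$ if $U(x+s\,\cdot)$ is within $\ep$, in mean square on the unit ball, of a $0$-homogeneous map invariant along a $j$-dimensional subspace of $\R^n$. The stratum $S^j_{\ep,r}$ consists of the points $x$ such that $u$ is not $(j+1,\ep)$-symmetric on $D_s(x)$ for any $s\in[r,1)$. By \cite[Theorem 1.3]{GJWXZ} and \cite[Theorems 1.3 and 1.4]{NV},
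\begin{equation}\label{eq:NV}
\Vol\big(D_r(S^j_{\ep,r})\cap D_1\big)\le C(n,N,\Lambda,\ep)\,r^{n-j},
\end{equation}
and $\bigcap_{r>0}S^j_{\ep,r}$ is $j$-rectifiable.

We claim that there is $\ep=\ep(n,N,\Lambda)>0$ such that $(n-k,\ep)$-symmetry on $D_s(x)$, with $x\in D_2$ and $s<1$, implies $r_u(x)\ge\ep s$. Otherwise, by monotonicity and compactness, rescaled counterexamples converge strongly to a homogeneous minimizer that is invariant along an $(n-k)$-dimensional subspace. By Theorem \ref{thm:known} the limit is constant. The small-energy gradient estimate (\cite[Theorem 2.7]{GJWXZ}, \cite{SU1}) then gives a contradiction.

Hence $\{r_u<r\}\cap D_2\subset S^{n-k-1}_{\ep,r/\ep}$ for $r<\ep$, and the volume estimate follows from \eqref{eq:NV}. The remaining assertions follow because $|\nabla u|\le1/r_u$ and $r_u=0$ on $\sing(u)$.\qed

\begin{thebibliography}{99}

\bibitem{Ba} A. Baldes, \emph{Stability and uniqueness properties of the equator map from a ball into an ellipsoid}, Math. Z. \textbf{185} (1984), 505--516.

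\bibitem{DR} F. Da Lio and T. Rivi\`ere, \emph{Three-term commutator estimates and the regularity of 1/2-harmonic maps into spheres}, Anal. PDE \textbf{4} (2011), 149--190.

\bibitem{DS} F. Duzaar and K. Steffen, \emph{An optimal estimate for the singular set of a harmonic map in the free boundary}, J. Reine Angew. Math. \textbf{401} (1989), 157--187.

\bibitem{Ga} P. Gajer, \emph{Riemannian metrics of positive scalar curvature on compact manifolds with boundary}, Ann. Global Anal. Geom. \textbf{5} (1987), 179--191.

\bibitem{GL} M. Gromov and H. B. Lawson, \emph{The classification of simply connected manifolds of positive scalar curvature}, Ann. of Math. (2) \textbf{111} (1980), 423--434.

\bibitem{GJWXZ} C.-Y. Guo, G.-C. Jiang, C. Wang, C.-L. Xiang and G.-F. Zheng, \emph{Quantitative stratification and global regularity for 1/2-harmonic mappings}, arXiv preprint, March 2026.

\bibitem{HL} R. Hardt and F.-H. Lin, \emph{Partially constrained boundary conditions with energy minimizing mappings}, Comm. Pure Appl. Math. \textbf{42} (1989), 309--334.

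\bibitem{He} F. H\'elein, \emph{Regularity and uniqueness of harmonic maps into an ellipsoid}, Manuscripta Math. \textbf{60} (1988), 235--257.

\bibitem{JK} W. J\"ager and H. Kaul, \emph{Rotationally symmetric harmonic maps from a ball into a sphere and the regularity problem for weak solutions of elliptic systems}, J. Reine Angew. Math. \textbf{343} (1983), 146--161.

\bibitem{KW} J. L. Kazdan and F. W. Warner, \emph{Curvature functions for compact 2-manifolds}, Ann. of Math. (2) \textbf{99} (1974), 14--47.

\bibitem{Kr} J. Krantz, \emph{Partial regularity of stable stationary harmonic maps into compact Lie groups}, arXiv:2609.35731.

\bibitem{Li1} X. Li, \emph{Optimal regularity of stable harmonic maps to spheres}, arXiv:2608.20272.

\bibitem{Li2} X. Li, \emph{Isolated singularities of harmonic maps with generic boundary data}, arXiv:2609.29994.

\bibitem{LW} F.-H. Lin and C. Wang, \emph{Stable stationary harmonic maps to spheres}, Acta Math. Sin. (Engl. Ser.) \textbf{22} (2006), 319--330.

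\bibitem{Lu} S. Luckhaus, \emph{Partial H\"older continuity for minima of certain energies among maps into a Riemannian manifold}, Indiana Univ. Math. J. \textbf{37} (1988), 349--367.

\bibitem{MP} V. Millot and M. Pegon, \emph{Minimizing 1/2-harmonic maps into spheres}, Calc. Var. Partial Differential Equations \textbf{59} (2020), Paper No. 55.

\bibitem{MS} V. Millot and Y. Sire, \emph{On a fractional Ginzburg--Landau equation and 1/2-harmonic maps into spheres}, Arch. Ration. Mech. Anal. \textbf{215} (2015), 125--210.

\bibitem{Mi} J. Milnor, \emph{Lectures on the $h$-cobordism theorem}, Princeton University Press, 1965.

\bibitem{MT} J. Morgan and G. Tian, \emph{Ricci flow and the Poincar\'e conjecture}, Clay Math. Monogr. \textbf{3}, Amer. Math. Soc., 2007.

\bibitem{NV} A. Naber and D. Valtorta, \emph{Rectifiable-Reifenberg and the regularity of stationary and minimizing harmonic maps}, Ann. of Math. (2) \textbf{185} (2017), 131--227.

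\bibitem{SU1} R. Schoen and K. Uhlenbeck, \emph{A regularity theory for harmonic maps}, J. Differential Geom. \textbf{17} (1982), 307--335.

\bibitem{SU2} R. Schoen and K. Uhlenbeck, \emph{Boundary regularity and the Dirichlet problem for harmonic maps}, J. Differential Geom. \textbf{18} (1983), 253--268.

\bibitem{SU3} R. Schoen and K. Uhlenbeck, \emph{Regularity of minimizing harmonic maps into the sphere}, Invent. Math. \textbf{78} (1984), 89--100.

\bibitem{Sm} S. Smale, \emph{Generalized Poincar\'e's conjecture in dimensions greater than four}, Ann. of Math. (2) \textbf{74} (1961), 391--406.

\end{thebibliography}
\end{document}
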